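\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Entire circle patterns and a four-sided Edrei theorem]
{Entire square grid circle patterns on the sphere and a four-sided Edrei theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schramm showed that the entire circle patterns on the Riemann sphere with the combinatorics of the square grid form an infinite-dimensional family. We prove that the discrete Schwarzian derivative of such a pattern has degree at most two, where the degree counts components of superlevel sets, and we prove a sharp Liouville theorem for it. We then classify all patterns of degree two. They are parameterized by one real number and by the Edrei parameters of four totally nonnegative Toeplitz matrices, one for each corner of the lattice. No growth or symmetry assumption is made.
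\end{abstract}
\maketitle

\section{Introduction}

An \emph{entire square grid pattern} is a family of oriented circles $C_v$, $v\in\Z^2$, on the Riemann sphere with the following properties. The four circles belonging to a unit square of $\Z^2$ pass through a common point, at which neighbouring circles are orthogonal and diagonally opposite ones touch externally. The four points obtained in this way on any one circle are distinct, and have the cyclic order of the corresponding squares. These patterns were introduced by Schramm as discrete locally univalent meromorphic functions. He attached to $C_v$ a cross-ratio $\tau(v)>0$ of its four points and proved the following.

\begin{thm}\cite{Sch}
A positive function $\tau$ on $\Z^2$ belongs to an entire pattern precisely if
\begin{equation}\label{e:Y}
\tau(x,y)^2=\frac{(1+\tau(x+1,y))\,(1+\tau(x-1,y))}
{(1+\tau(x,y+1)^{-1})\,(1+\tau(x,y-1)^{-1})}.
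\end{equation}
It determines the pattern up to M\"obius transformations and one positive parameter. The set of entire patterns is infinite-dimensional.
\end{thm}

The function $\log\tau$ plays the role of the real part of the Schwarzian derivative, and \eqref{e:Y} that of Laplace's equation. In the smooth theory every entire harmonic function occurs. For \eqref{e:Y} one has the elementary solutions
\begin{equation}\label{e:examples}
\tau=\text{const},\qquad \tau=e^{\lambda(x-y)},\qquad
\tau=\frac{\cosh \lambda x}{\cosh \lambda y},
\end{equation}
which imitate harmonic polynomials of degree $0$, $1$ and $2$. They correspond to the exponential function, a quotient of Airy functions and the error function. Schramm's theorem leaves two questions open. Does this list continue to higher degree? And what are the infinitely many parameters?

A harmonic polynomial of degree $d$ has superlevel sets with $d$ components. In these terms the answer to the first question is negative.

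\begin{prop}\label{p:intro}
Let $\tau$ be any positive solution of \eqref{e:Y} on $\Z^2$.
\begin{enumerate}
\item For every $t>0$, each of the sets $\{\tau>t\}$ and $\{\tau<t\}$ has at most two connected components.
\item If $\limsup_{|v|\to\infty}|v|^{-1}\log\tau(v)\le0$, then $\tau$ is constant.
\end{enumerate}
\end{prop}

Both statements are sharp, by \eqref{e:examples}. Our main result, Theorem~\ref{t:main}, also answers the second question for all patterns of the maximal degree two. At each corner of $\Z^2$ such a pattern has asymptotic parameters $(\alpha,\beta,\gamma)$, subject to the same conditions as in Edrei's theorem on totally nonnegative Toeplitz matrices. Together with one real number they determine the pattern, and all admissible values occur. We do not parameterize the patterns of degree one.

The closest earlier results are those of \cite{Sch}, where the Dirichlet problem for \eqref{e:Y} is solved and the exponential patterns are characterized by a boundedness condition. Explicit patterns for power functions were studied by Agafonov and Bobenko \cite{AB}, and hexagonal packings of Airy type by Bobenko and Hoffmann \cite{BH}. For hexagonal packings in the plane, Doyle's conjecture says that only exponential spirals occur. It has recently been proved \cite{D1,D2}, but its square grid analogue is false \cite{Sch}. Equation \eqref{e:Y} is also known as the constant $Y$-system. On a finite rectangle with the standard boundary conditions it has a unique positive solution, see \cite{KNS,HR}.

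\subsection{Overview of the paper}
In Section~\ref{s:prelim} we replace a pattern by a separately concave potential. In Section~\ref{s:corner} we read the potential as a flow, obtain the Edrei parameters of a corner, and find the asymptotics of the flow by comparison with a rational solution. The main theorem is stated in Section~\ref{s:main}.

Section~\ref{s:strips} contains two lemmas which force $\tau$ to grow exponentially along a row. Combined with an energy estimate they give the bound on the degree in Section~\ref{s:degree}. The last two sections prove uniqueness and existence in degree two. Schramm's description of patterns by their invariants is the only result about circle patterns that we assume.

\section{Preliminaries}\label{s:prelim}

Let $e_1,e_2$ be the standard basis of $\Z^2$. We write $\nabla_x,\nabla_y$ for forward differences and $\Delta_x,\Delta_y$ for centred second differences. Connectedness always refers to the nearest neighbour graph.

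\subsection{M\"obius invariants}
Label each unit square by its lower left corner $v$, and let $z(v)$ be the common point of its four circles. Set
\[
\tau(v)=\frac{|z(v)-z(v-e_2)|\;|z(v-e_1)-z(v-e_1-e_2)|}
{|z(v)-z(v-e_1)|\;|z(v-e_2)-z(v-e_1-e_2)|},
\]
and $p=\tau/(1+\tau)$, $q=1/(1+\tau)$. If $z(v)$ is sent to $\infty$, the four circles through it bound a rectangle. Let $\sigma(v)$ be the length of the side on $C_v$ divided by the length of an adjacent side. In this normalization Schramm's discrete Cauchy--Riemann equations are
\begin{equation}\label{e:CR}
\sigma(v)p(v)=\sigma(v-e_1)p(v+e_2),\qquad
\sigma(v)q(v)=\sigma(v-e_2)q(v+e_1).
\end{equation}
To check the first, put $z(v)=\infty$ and $z(v-e_1)=0$. The two sides of the rectangle at $0$ have lengths $A,B$ with $A/B=\sigma(v)$. They carry the points $z(v-e_1\mp e_2)$ at distances $p(v)A$ and $p(v+e_2)B$ from $0$, and inversion at $0$ gives the formula. The second is checked in the same way.

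By \cite{Sch}, entire patterns up to M\"obius transformations correspond bijectively to pairs $(\tau,\sigma)$ of positive functions satisfying \eqref{e:CR}.

\subsection{The potential}
Put
\[
h=\log\tau,\qquad m=\log\sigma,\qquad P=\log(1+e^h),\qquad Q=\log(1+e^{-h}).
\]
Thus $p=e^{-Q}\le P$ and $q=e^{-P}\le Q$. We have $Q=\omega(P)$ and $P=\omega(Q)$, where $\omega(s)=-\log(1-e^{-s})$. Equations \eqref{e:CR} become
\begin{equation}\label{e:CRlog}
\nabla_xP(v)=m(v-e_2)-m(v),\qquad \nabla_yQ(v)=m(v-e_1)-m(v).
\end{equation}
They are equivalent to the existence of a function $f$ with
\[
\Delta_xf=-Q,\qquad \Delta_yf=-P,\qquad \nabla_x\nabla_yf=m.
\]
Indeed one can impose the third equation everywhere and the first two on the respective axes, from which \eqref{e:CRlog} propagates them. Hence patterns up to M\"obius transformations are the same as functions $f:\Z^2\to\R$ with
\begin{equation}\label{e:H}
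e^{\Delta_xf}+e^{\Delta_yf}=1,
\end{equation}
up to addition of affine functions. We call such an $f$ a \emph{solution}. For $e^f$ this is the stationary Hirota equation, compare \cite{Sch,AB}.

The symmetries of the lattice act on solutions. Reflection in a coordinate axis inverts $\sigma$, and exchange of the coordinates inverts $\tau$.

For an arbitrary function $h$, define $P$ and $Q$ as above and set
\begin{equation}\label{e:D}
\D h(v):=\Delta_xP(v)-\Delta_yQ(v)=\sum_{v'\sim v}k_{vv'}\,(h(v')-h(v)).
\end{equation}
The weights $k_{vv'}=k_{v'v}\in(0,1)$ are difference quotients of $P$ or $-Q$ with respect to $h$. They are bounded away from $0$ if $h$ is bounded. Raising the values of $h$ at neighbours of $v$ increases $\D h(v)$. Equation \eqref{e:Y} says $\D h=0$, so its solutions obey the strong maximum and minimum principles.

\subsection{Slopes at infinity}
A solution $f$ is concave in each variable. So $w:=\nabla_xf$ decreases in $x$, and the limit
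\[
R_E(y):=\lim_{x\to\infty}w(x,y)=\lim_{x\to\infty}\frac{f(x,y)}x\ \in[-\infty,\infty)
\]
exists and is a concave function of $y$. In the same way we have concave functions
\[
R_W(y)=\lim_{x\to\infty}\frac{f(-x,y)}x,\quad
R_N(x)=\lim_{y\to\infty}\frac{f(x,y)}y,\quad
R_S(x)=\lim_{y\to\infty}\frac{f(x,-y)}y.
\]
Call the eastern direction \emph{active} if $R_E\not\equiv-\infty$, and likewise for the others. The value $R_E(y)$ is finite precisely if $\sum_{x\ge0}Q(x,y)<\infty$. By concavity such $y$ form an interval, and $h(x,y)\to\infty$ as $x\to\infty$ for each of them. Note also that
\begin{equation}\label{e:neg}
R_E(y)+R_W(y)=-\sum_{x\in\Z}Q(x,y)<0.
\end{equation}

\section{Corners and total positivity}\label{s:corner}

By the theorem of Edrei \cite{Ed}, which completed work of Aissen, Schoenberg and Whitney \cite{ASW}, an infinite unipotent triangular Toeplitz matrix $(t_{i-j})$ has nonnegative minors precisely if
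\begin{equation}\label{e:Edrei}
\sum_{n\ge0}t_nz^n=e^{\gamma z}\prod_{j\ge0}\frac{1+\beta_jz}{1-\alpha_jz},
\end{equation}
where $\gamma\ge0$ and $\alpha,\beta$ are nonincreasing summable sequences of nonnegative numbers. We call such a triple $(\alpha,\beta,\gamma)$ an \emph{Edrei triple} if \eqref{e:Edrei} is not rational. This means that $\gamma>0$ or that infinitely many $\alpha_j$ or $\beta_j$ are nonzero. In that case $\log\det(t_{x+i-j})_{i,j=1}^y$ satisfies \eqref{e:H} for $x,y\ge1$. We will not use these facts, but they explain the parameters which now appear.

\subsection{The flow}
Given a solution, put $a=\sigma q$ and $b=\sigma p$. From \eqref{e:CR} we get
\begin{gather}
a(v)+b(v)=\sigma(v)=a(v+e_2)+b(v+e_1),\label{e:flow}\\
a(v)\,b(v-e_2)=a(v-e_1)\,b(v).\label{e:closed}
\end{gather}
We regard $a(v)$ as a flow from $v-e_2$ to $v$, and $b(v)$ as a flow from $v-e_1$ to $v$. By \eqref{e:flow} the flow is conserved, and the amount passing through $v$ is $\sigma(v)$. These are Givental's critical point equations \cite{Giv}, whose positive solutions on a finite triangle were related to totally nonnegative Toeplitz matrices by Rietsch \cite{Rie}.

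Suppose that east and north are active. Choose $y_E$ and $x_N$ with $R_E(y_E)$ and $R_N(x_N)$ finite. The \emph{north-east quadrant} is $\{x\ge x_N,\ y\ge y_E\}$. For $j\ge0$ set
\begin{equation}\label{e:ab}
\alpha_j=e^{R_E(y_E+j+1)-R_E(y_E+j)},\qquad
\beta_j=e^{R_N(x_N+j+1)-R_N(x_N+j)},
\end{equation}
with the value $0$ whenever the first term in the exponent is $-\infty$. The \emph{flux} of the quadrant is its total inflow,
\begin{equation}\label{e:flux}
\Gamma=\sum_{x\ge x_N}a(x,y_E)+\sum_{y\ge y_E}b(x_N,y).
\end{equation}

\begin{lem}\label{l:corner}
The flux is finite. With $\gamma:=\Gamma-\sum\alpha_j-\sum\beta_j$ we obtain an Edrei triple $(\alpha,\beta,\gamma)$, and $\gamma$ does not depend on the choice of $x_N$ and $y_E$.
\end{lem}

\begin{proof}
Translate so that $x_N=y_E=0$. Since $m=\nabla_yw$, we have $\sigma(x,0)\to\alpha_0<\infty$. As $a\le\sigma Q$, the first sum in \eqref{e:flux} converges, and so does the second by symmetry. Conservation of the flow gives
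\begin{equation}\label{e:diag}
\sum_{x,y\ge0,\ x+y=n}\sigma(x,y)\ \nearrow\ \Gamma\qquad(n\to\infty),
\end{equation}
as well as $\sum_{x\ge0}a(x,y)\le\Gamma$ for all $y\ge0$. Since
\[
\sigma(x+1,y)-\sigma(x,y)=a(x+1,y)-a(x,y+1),
\]
the limit $\alpha'_y=\lim_{x\to\infty}\sigma(x,y)$ exists. It equals $\alpha_y$ if $R_E(y)$ is finite. Moreover $\alpha'_y\le\alpha'_{y-1}$, since otherwise \eqref{e:CRlog} would make $P(x,y)$ negative for large $x$. Therefore $\alpha'=\alpha$. Similarly $\sigma(x,y)\to\beta_x$ as $y\to\infty$.

Now \eqref{e:diag} shows that $\gamma\ge0$. It also shows that for $x,y\ge0$ the total inflow to the quadrant with corner $(x,y)$ is
\begin{equation}\label{e:shifted}
\gamma+\sum_{j\ge y}\alpha_j+\sum_{j\ge x}\beta_j.
\end{equation}
This proves that $\gamma$ is independent of the choices. The inflow is positive for all $x,y$, so \eqref{e:Edrei} is not rational.
\end{proof}

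\subsection{Asymptotics of the flow}
Keep $x_N=y_E=0$. By \eqref{e:flow} there is a function $c$ with
\[
\nabla_xc=a,\qquad \nabla_yc=-b,\qquad \sigma(v)=c(v+e_1)-c(v+e_2).
\]
The inflow \eqref{e:shifted} equals $c(\infty,y)-c(x,\infty)$. We may therefore normalize $c$ so that
\[
c(\infty,y)=\gamma+\sum_{j\ge y}\alpha_j,\qquad c(x,\infty)=-\sum_{j\ge x}\beta_j.
\]

\begin{prop}\label{p:asym}
As $x+y\to\infty$ in the quadrant,
\[
c(x,y)=\sum_{j\ge y}\alpha_j-\sum_{j\ge x}\beta_j+\gamma\,\frac{x}{x+y}+o(1).
\]
\end{prop}

\begin{proof}
The claim is clear when one coordinate is fixed. So it suffices to show that $c-\gamma x/(x+y)\to0$ when both coordinates tend to infinity. If $\gamma=0$ this follows from $c(x,\infty)\le c(x,y)\le c(\infty,y)$. Assume $\gamma>0$.

Equation \eqref{e:closed} has a comparison principle. Let $c'$ be another function whose increments $a',b'$ are positive and satisfy \eqref{e:closed} at $v$. If $c-c'$ has a local maximum at $v$, then
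\[
a(v)\le a'(v),\quad b(v-e_2)\le b'(v-e_2),\quad
a(v-e_1)\ge a'(v-e_1),\quad b(v)\ge b'(v).
\]
By \eqref{e:closed} all four are equalities, so the maximum spreads to the neighbours of $v$.

On the half-strip $0\le x\le K$, $y\ge0$, with the origin omitted, consider
\[
B(x,y)=\frac{x\,(y+K)}{K\,(x+y)}.
\]
At an interior point its increments $a',b'$ are positive, and
\[
\frac{a'(v)}{a'(v-e_1)}=\frac{x+y-1}{x+y+1}=\frac{b'(v)}{b'(v-e_2)}.
\]
So $B$ satisfies \eqref{e:closed}. It equals $0$ for $x=0$, and $1$ for $x=K$ or $y=0$.

Given $\eps>0$, choose $l$ so that $c(0,y)\le\eps$ and $c(\infty,y)\le\gamma+\eps$ for $y\ge l$. Then $c(x,l+y)-\eps-\gamma B(x,y)$ is nonpositive on the boundary of the half-strip and has negative limits as $y\to\infty$. Hence it is nonpositive throughout. Letting $K\to\infty$ gives
\[
c(x,l+y)\le\eps+\gamma\,\frac x{x+y},
\]
which is the required upper bound. The lower bound is the same statement for the solution $f(y,x)$, whose function $c$ is $\gamma-c(y,x)$.
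\end{proof}

\section{Statement of the main theorem}\label{s:main}

\begin{defn}
The \emph{degree} of an entire pattern is $0$ if $\tau$ is constant. Otherwise it is the supremum over $t>0$ of the number of connected components of $\{\tau>t\}$.
\end{defn}

If all four directions are active, we apply Lemma~\ref{l:corner} to the four solutions $f(\pm x,\pm y)$. This gives numbers $\gamma_{NE},\gamma_{NW},\gamma_{SW},\gamma_{SE}$.

\begin{defn}
An \emph{admissible datum} consists of four concave functions
\[
R_E,\ R_W,\ R_N,\ R_S:\ \Z\to[-\infty,\infty),
\]
none identically $-\infty$, and four numbers $\gamma_{NE},\gamma_{NW},\gamma_{SW},\gamma_{SE}$, such that
\begin{enumerate}
\item[(i)] $R_E+R_W<0$ everywhere;
\item[(ii)] at each corner, the sequences given by \eqref{e:ab} or its reflection form an Edrei triple with the number $\gamma$ of that corner.
\end{enumerate}
We identify two data if their numbers $\gamma$ agree and their functions are related by
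\[
(R_E,R_W,R_N,R_S)\longmapsto(R_E+s,\ R_W-s,\ R_N+s',\ R_S+s''),\qquad s,s',s''\in\R.
\]
\end{defn}

By \eqref{e:neg} and Lemma~\ref{l:corner}, a pattern with four active directions has a well-defined admissible datum.

\begin{thm}\label{t:main}
\begin{enumerate}
\item Suppose $\tau$ is not constant, and let $t>0$. Then $\{\tau>t\}$ has one or two components, each containing a horizontal ray on which $\tau$ grows at least exponentially. The same holds for $\tau^{-1}$, with vertical rays. In particular every entire pattern has degree at most two.
\item The degree is two precisely if all four directions are active.
\item Taking the datum is a bijection from the entire patterns of degree two, up to M\"obius transformations, onto the admissible data.
\end{enumerate}
\end{thm}

Proposition~\ref{p:intro} follows at once from (1).

\begin{rem}
The sequences $\alpha$ and $\beta$ are the limits of $\sigma^{\pm1}$ along rows and columns, and they determine the four functions $R$ up to constants. Apart from the four Edrei triples, a datum therefore contains one more parameter, the sum of the constants in $R_E$ and $R_W$. By (i) it ranges over an open half-line or over $\R$. For the third solution in \eqref{e:examples} the sequences are geometric and all $\gamma$ vanish.

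If $\tau(-v)=\tau(v)$ and $\tau$ is not constant, then all four directions are active by (1). So the patterns of degree one, which the theorem does not parameterize, are never centrally symmetric.
\end{rem}

\section{Two lemmas on strips}\label{s:strips}

If $\D h\ge0$, then $\Delta_xP\ge\Delta_yQ\ge-2\omega(P)$. The first lemma says that under this inequality $P$ keeps growing once it is large and increasing. In both lemmas $x_1=\infty$ is allowed.

\begin{lem}\label{l:persist}
For every $\eta>0$ there is $L>0$ with the following property. Let $P$ be a positive sequence with $\Delta P(x)\ge-2\omega(P(x))$ for $x_0\le x<x_1$. If $P(x_0)\ge L$ and $P(x_0)-P(x_0-1)\ge2\eta$, then $P(x)\ge L+\eta(x-x_0)$ for $x_0\le x\le x_1$.
\end{lem}

\begin{proof}
Choose $L$ with $2\sum_{j\ge0}\omega(L+j\eta)\le\eta$. By induction all later increments of $P$ are at least $\eta$.
\end{proof}

\begin{lem}\label{l:strip}
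Let $F$ be a function on $\{x_0\le x\le x_1,\ |y|\le r\}$, and put $P=-\Delta_yF$ and $w=\nabla_xF$. Assume that $P>0$ for $x<x_1$, $|y|<r$, and that for $x_0<x<x_1$
\[
\Delta_xF\ge-\omega(P)\ \text{ if }|y|<r,\qquad \Delta_xF\le0\ \text{ if }|y|=r.
\]
If $w(x_0,\pm r)\le w(x_0,0)-3r$, then for every $x$ with $x_0<x\le x_1$ there is a $y$ with $|y|<r$ such that
\[
P(x,y)\ge\frac{x-x_0}r\qquad\text{and}\qquad w(x-1,y)\ge w(x_0,0)-3r.
\]
\end{lem}

\begin{proof}
We may assume $x_0=0$ and $w(0,0)=0$. Set
\[
G(x,y)=F(x,y)-F(0,y)+\frac{xy^2}{2r},\qquad M(x)=\max_{|y|\le r}G(x,y).
\]
We show by induction on $x\ge1$ that
\begin{equation}\label{e:M}
M(x)-M(x-1)\ge-\sum_{j=1}^{x-1}\omega(j/r).
\end{equation}
The right hand side exceeds $-2r$, because $\omega$ is decreasing with integral $\pi^2/6$. The case $x=1$ holds since $M(0)=0=G(1,0)$.

Suppose \eqref{e:M} holds up to $x$. Then $M(x)>-2rx$, whereas $G(x,\pm r)\le-\frac52rx$. So $M(x)$ is attained at some $y$ with $|y|<r$. There $\Delta_yG\le0$, that is, $P(x,y)\ge P(0,y)+x/r$. If $x<x_1$ it follows that
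\[
M(x+1)-2M(x)+M(x-1)\ge\Delta_xG(x,y)\ge-\omega(x/r),
\]
which completes the induction. For the same $y$ we have
\[
w(x-1,y)+\frac r2\ge G(x,y)-G(x-1,y)\ge M(x)-M(x-1)>-2r.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{t:main}.(1) and (2)}\label{s:degree}

Both parts come from the following statement about subsolutions. Let $S_n$ be the cycle $\max(|x|,|y|)=n$.

\begin{prop}\label{p:key}
Let $h:\Z^2\to\R$ be bounded below, with $\D h\ge0$ outside a finite set. Suppose there are $s<t$ such that for all large $n$ the cycle $S_n$ meets both $\{h\le s\}$ and $\{h\ge t\}$. Then $h$ grows at least linearly along some horizontal ray.
\end{prop}

\begin{proof}
Suppose there is no such ray. We first show that $\D h$ is summable. Let $r$ be so large that $\D h\ge0$ for $|x|\ge r$. Define $F$ on the strip $|y|\le r$ by $F(x,\pm r)=0$ and $-\Delta_yF=P$. Then
\[
F(x,0)=\frac12\sum_{|y|<r}(r-|y|)P(x,y).
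\]
For $|x|\ge r$ the function $\Delta_xF+Q$ has second difference $-\D h\le0$ in $y$, and it is positive at $y=\pm r$. Hence $\Delta_xF\ge-\omega(P)$ there.

Assume $\nabla_xF(x_0,0)\ge3r$ for some $x_0\ge r$. By Lemma~\ref{l:strip} there is a row on which $P(x,y)-x/(2r)$ is unbounded above as $x\to\infty$. At its record values $P$ is arbitrarily large and has just increased by at least $1/(2r)$. By Lemma~\ref{l:persist}, $P$ and hence $h$ grow linearly on this row, contrary to assumption. Therefore $F(2r,0)-F(r,0)\le3r^2$. In the same way $F(-2r,0)-F(-r,0)\le3r^2$.

Let
\[
\phi(x,y)=\min\{1,(2-|x|/r)_+\}\cdot(1-|y|/r)_+.
\]
Summation by parts gives
\[
\sum\phi\,\Delta_xP=\frac2{r^2}\big(F(2r,0)-F(r,0)+F(-2r,0)-F(-r,0)\big)\le12.
\]
Also $\sum|\Delta_y\phi|\le12$, and $Q$ is bounded because $h$ is bounded below. So $\sum\phi\,\D h$ is bounded above independently of $r$. Letting $r\to\infty$ we obtain $\sum|\D h|<\infty$.

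Next let $\bar h=\min(h,t)$. At a point where $h\le t$ we have $\D\bar h\le\D h$, and elsewhere $\D\bar h\le0$. Let $k_{vv'}$ be the weights \eqref{e:D} of the bounded function $\bar h$, and put $\theta=t-\bar h\ge0$. Summing over edges, we have the identity
\[
\sum k_{vv'}\big(\phi\theta(v)-\phi\theta(v')\big)^2
=\sum_v\phi^2\theta\,\D\bar h+\sum k_{vv'}\,\theta(v)\theta(v')\big(\phi(v)-\phi(v')\big)^2.
\]
The right hand side is bounded above independently of $r$, and the weights are bounded away from $0$. Thus $\sum(\theta(v)-\theta(v'))^2<\infty$. But the edges of $S_n$ contribute at least $(t-s)^2/(8n)$ to this sum for all large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}.(1)]
Let $h=\log\tau$ be nonconstant. Take $s$ such that $\{h\le s\}$ and $\{h>s\}$ are both nonempty. Let $\Omega$ be a component of the second set, and $t$ a value of $h$ on $\Omega$. By the maximum and minimum principles, all components of $\{h\ge t\}$ and of $\{h\le s\}$ are infinite.

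The function $h_\Omega$ equal to $h$ on $\Omega$ and to $s$ elsewhere satisfies $\D h_\Omega\ge0$. By Proposition~\ref{p:key}, $\Omega$ contains a horizontal ray on which $h$ grows linearly. Exchanging the coordinates gives the corresponding statement for $-h$. In particular $h$ is unbounded in both directions, so every $s$ is allowed.

Two such rays which point east lie in rows where $R_E$ is finite. On all rows between them $h\to\infty$ as well, so far out they are joined within $\{h>s\}$. The same holds in the west. Hence there are at most two components.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}.(2)]
Suppose all directions are active. Join a northern and a southern ray on which $h\to-\infty$ by a finite path. On the resulting infinite path $h\le s$ for some $s$. This path separates an eastern from a western component of $\{h>s\}$, so the degree is two.

Conversely, suppose $\{h>s\}$ has two components. One contains an eastern ray and the other a western ray on which $h$ grows linearly, so these directions are active. Join the tails of the two rays to a simple path, and let $U$ be the set of vertices on its northern side. Put $\tilde h=\min(h,s+1)$ on $U$ and $\tilde h=s+1$ elsewhere. Then $\D\tilde h\le0$ outside a finite set.

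For large $n$ the arc $S_n\cap U$ connects the two rays, so it contains a point with $h\le s$. Apply Proposition~\ref{p:key} to $-\tilde h(y,x)$. We obtain a vertical ray in $U$ on which $h$ tends to $-\infty$ at least linearly. So north is active, and so is south by symmetry.
\end{proof}

\section{Proof of Theorem \ref{t:main}.(3): uniqueness}\label{s:unique}

Let $f$ and $f'$ be solutions with the same datum, and put $g=f'-f$. After adding a linear function to $f'$ we may assume that for some $\kappa\in\R$
\[
R'_E=R_E,\qquad R'_W=R_W,\qquad R'_N=R_N+\kappa,\qquad R'_S=R_S+\kappa.
\]
By \eqref{e:H}, at every point $\Delta_xg$ and $\Delta_yg$ are both zero or have strictly opposite signs. Hence $g$ obeys the strong maximum and minimum principles. It still does so after we subtract any linear combination of $1$, $x$, $y$ and $xy$.

\begin{lem}\label{l:growth}
We have $g(v)=\kappa|y|+o(|v|)$.
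\end{lem}

\begin{proof}
The four quadrants cover all but finitely many points. So it suffices to treat the north-east one, with $x_N=y_E=0$. Put $u(v)=f(v+e_1+e_2)-f(v)$. Then
\[
a(v)=e^{u(v)-u(v-e_2)},\qquad b(v)=e^{u(v)-u(v-e_1)}.
\]
We first show that $u'-u=o(x+y)$. Set
\[
\log\lambda_n=\sum_{j>n}\big(Q(j,0)+P(0,j)\big),\qquad
\bar u(x,y)=u(x,y)+\sum_{0\le n<x+y}\log\lambda_n.
\]
Since $\lambda_n\searrow1$, we have $\bar u-u=o(x+y)$. The flow defined by $\bar u$ is that of $u$, multiplied by $\lambda_n$ on the edges from $x+y=n$ to $x+y=n+1$.

Count only edges with both ends in the quadrant. For $u'$, the inflow at each vertex is then at most the outflow. For $\bar u$, the inflow is at least the outflow at every vertex other than the origin. Indeed $\lambda_{n-1}\ge\lambda_n$ in the interior, while $\lambda_{n-1}p(n,0)\ge\lambda_n$ and $\lambda_{n-1}q(0,n)\ge\lambda_n$ on the two sides.

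We claim that $D=u'-\bar u$ satisfies $D\le D(0)$. Suppose $D(v)>D(0)$, and let $T_n$ be the triangle $x,y\ge0$, $x+y\le n$, with $n$ large. Let $A_0$ be the component of $v$ in $T_n\cap\{D>D(0)\}$. Let $B$ be the component of the origin in $T_n\setminus A_0$, and put $A=T_n\setminus B$. Both $A$ and $B$ are connected, and on every edge between them $D$ is strictly larger at the end in $A$.

Consequently each such edge contributes more to the net flow from $B$ to $A$ for $u'$ than for $\bar u$. One of these edges lies on a fixed path from $0$ to $v$. So the two net flows differ by at least some $J>0$ which is independent of $n$. Writing $I=A\cap\{x+y=n\}$ and summing inflow and outflow over $A$, we get
\[
\sum_I\sigma'\ \ge\ \lambda_n\sum_I\sigma+J\ \ge\ \sum_I\sigma+J.
\]
By planarity the connected sets $A$ and $B$ cannot interlace on the side $x+y=n$, so $I$ consists of at most two intervals. On an interval the sum of $\sigma'-\sigma$ telescopes to a difference of two values of $c'-c$. These values tend to $0$ by Proposition~\ref{p:asym}, a contradiction. This proves the claim.

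Exchanging $f$ and $f'$ gives the opposite bound. Hence $g_0=g-\kappa y$ satisfies
\[
g_0(x+1,y+1)-g_0(x,y)=o(x+y).
\]
Fix $\eps>0$. By the assumption on the slopes there is a $C$ with $|g_0|\le C+\eps(x+y)$ on the two sides of the quadrant. Summing along diagonals, we find numbers $\delta_n\to0$ such that
\[
|g_0|\le C+\eps(x+y)+\delta_n\,n\min(x,y)\qquad\text{on }[0,n]^2.
\]
On the boundary of this square $n\min(x,y)=xy$. By the maximum principle, $|g_0|\le C+\eps(x+y)+\delta_nxy$ holds throughout the square. Letting $n\to\infty$ proves the lemma.
\end{proof}

We finish with a discrete version of Bernstein's theorem on saddle surfaces \cite{Ber}.

\begin{lem}
The function $g$ is affine.
\end{lem}

\begin{proof}
Suppose the second differences of $g$ are nonzero at some point. We may take this point to be the origin and assume $g(0)=0$. For $(\xi,\eta)$ in a nonempty open set, the function $G=g-\xi x-\eta y$ has one strict sign at $\pm e_1$ and the opposite sign at $\pm e_2$. Choose such a pair with $\xi\ne0$ and $\eta\ne\pm\kappa$.

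We have $G=G_\infty+o(|v|)$, where $G_\infty=\kappa|y|-\xi x-\eta y$. This function vanishes on exactly two rays, one in the upper and one in the lower half-plane, and neither lies on an axis. It is positive on one of the two sectors between them. The distant points of any closed subsector of this sector all lie in one and the same component of $\{G>0\}$.

Suppose $\Omega$ is another component. Its distant points approach the two rays in direction, so $G=o(|v|)$ on $\Omega$. One of the functions $\pm x,\pm xy$ is positive on both rays. Adding a constant to it, we obtain a function $\Psi$ which is positive on $\Omega$ and its neighbours and grows at least linearly there. The maximum principle gives $G\le\eps\Psi$ on $\Omega$ for every $\eps>0$, which is absurd.

Thus $\{G>0\}$ is connected, and so is $\{G<0\}$ by the same argument. This contradicts the alternation of signs around the origin, by planarity. So $\Delta_xg=\Delta_yg=0$, and since $g=O(|v|)$ it is affine.
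\end{proof}

\section{Proof of Theorem \ref{t:main}.(3): existence}\label{s:exist}

Fix an admissible datum. By condition (ii) each of its four functions tends to $-\infty$ at both ends. We take the base points $y_E,y_W,x_N,x_S$ to be their largest maximizers.

\subsection{Limits of solutions on squares}
A \emph{solution of size $n$} is a function on the points of $[-n,n]^2$ and their neighbours which satisfies \eqref{e:H} on $[-n,n]^2$. Its eastern slopes are the numbers $w(n,y)$. Its north-east flux is \eqref{e:flux}, with the sums restricted to $x<n$ and $y<n$. The other slopes and fluxes are defined by symmetry.

Call a sequence $f_k$ of solutions of sizes $n_k\to\infty$ \emph{approximating} if
\begin{itemize}
\item its eastern and western slopes converge pointwise to $R_E$ and $R_W$;
\item its northern and southern slopes converge pointwise to $R_N$ and $R_S$, each after addition of a constant depending on $k$;
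\item its four fluxes converge to finite limits.
\end{itemize}
We pass to subsequences without further mention. Say that row $y$ is \emph{tight} in the east if
\[
\lim_{X\to\infty}\ \limsup_{k\to\infty}\sum_{X<x\le n_k}Q_k(x,y)=0.
\]
A row is tight if there is an $\eta>0$ such that
\begin{equation}\label{e:crit}
\liminf_{k\to\infty}\big(m_k(x,y-1)-m_k(x,y)\big)>2\eta\qquad\text{for all large }x.
\end{equation}
Indeed, by \eqref{e:CRlog} the hypotheses of Lemma~\ref{l:persist} then hold at a fixed $x_0$ for all large $k$.

\begin{lem}\label{l:retain}
For an approximating sequence there is an $X_0$ such that $w_k(x,y_E)$ is uniformly bounded for $x\ge X_0$. Row $y_E$ is tight, and
\[
\lim_{x\to\infty}\lim_{k\to\infty}w_k(x,y)=R_E(y)\qquad\text{for all }y.
\]
The same holds in the other three directions, with the constants added in the north and south.
\end{lem}

\begin{proof}
Let $y_E=0$, and let $C$ bound the fluxes. By conservation, the sum of $\sigma_k$ along an antidiagonal of the north-east quadrant is at most $C$. The same holds for $\sigma_k^{-1}$ along a diagonal of the south-east quadrant. An $r\times r$ block meets fewer than $2r$ such lines. So among any $r$ consecutive columns to the right of $x_N$ and $x_S$ there is, for large $k$, a column $x$ with
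\[
\sum_{0\le y<r}\sigma_k(x,y)+\sum_{-r\le y<0}\sigma_k(x,y)^{-1}\le4C.
\]
The inequality of the arithmetic and geometric means gives
\begin{equation}\label{e:amgm}
w_k(x,\pm r)\le w_k(x,0)+r\log(4C/r).
\end{equation}
Fix $r\ge4Ce^3$. Lemma~\ref{l:strip} shows that $w_k(x,0)\le\max_{|y|<r}w_k(n_k,y)+3r$. As $w_k$ decreases in $x$, this gives a uniform upper bound on row $0$ for $x\ge X_0$. The lower bound is $w_k(n_k,0)$.

Since $\sigma_k\le C$ above this row and $\sigma_k^{-1}\le C$ below it, we may assume that $w_k(x,y)$ converges in $[-\infty,\infty)$ for $x\ge X_0$. Let $\tilde R(y)$ be the double limit in the statement. Then $\tilde R\ge R_E$ by monotonicity. If $\tilde R(y)$ is finite, equality at $y$ is equivalent to tightness of row $y$. By \eqref{e:amgm}, $\tilde R(y)/|y|\to-\infty$ as $|y|\to\infty$.

Suppose $\tilde R(y_1)>R_E(y_1)$. As $R_E$ is concave, there is an affine function $\ell\ge R_E$ with $\ell(y_1)<\tilde R(y_1)$. Let $y$ be the largest maximizer of $\tilde R-\ell$. Then $\tilde R(y)>\ell(y)$ and
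\[
2\tilde R(y)-\tilde R(y-1)-\tilde R(y+1)>0.
\]
The second inequality implies \eqref{e:crit}. So row $y$ is tight and $\tilde R(y)=R_E(y)\le\ell(y)$, a contradiction. Thus $\tilde R=R_E$, and in particular row $0$ is tight.
\end{proof}

\begin{lem}\label{l:limit}
Suppose in addition that $w_k(v)$ is bounded for every $v$. Then, modulo affine functions, $f_k$ converges to a solution on $\Z^2$. Its slopes at infinity are $R_E$ and $R_W$, and up to constants $R_N$ and $R_S$. Its fluxes are the limits of those of $f_k$.
\end{lem}

\begin{proof}
We may assume that $w_k$ converges, and with it $m_k$ and $Q_k$. If $Q_k(v)\to0$, then $P_k(v)\to\infty$. By \eqref{e:CRlog} the same then happens along the whole row of $v$, so $\lim w_k$ is constant on this row. By Lemma~\ref{l:retain} this contradicts $R_E+R_W<0$. Therefore $P_k$ also has finite limits, and we obtain a solution.

Its slopes are given by Lemma~\ref{l:retain}. The fluxes pass to the limit by tightness, because $a_k\le CQ_k$ and $b_k\le CP_k$ in the north-east quadrant, and similarly in the others.
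\end{proof}

\subsection{Finite data with all $\gamma$ equal to zero}\label{s:finite}
Assume that the four functions are finite everywhere and that the four numbers $\gamma$ vanish. We construct solutions on squares by minimizing a dilogarithm sum, as is usual for $Y$-systems, see \cite{Zag}. Prescribe
\begin{alignat*}{2}
w(n,y)&=R_E(y),&\qquad w(-n-1,y)&=-R_W(y),\\
m(x,n)&=R_N(x+1)-R_N(x),&\qquad m(x,-n-1)&=R_S(x)-R_S(x+1).
\end{alignat*}
The unknowns are the $w(x,y)$ with $-n\le x<n$ and $|y|\le n$. We impose the constraints $Q(x,y):=w(x-1,y)-w(x,y)\ge0$ on $[-n,n]^2$. By condition (i) they define a compact polytope with nonempty interior. On it minimize
\begin{multline*}
\sum_{v\in[-n,n]^2}\operatorname{Li}_2\big(e^{-Q(v)}\big)
+\frac12\sum_{-n\le x,y<n}\big(\nabla_yw(x,y)\big)^2\\
-\sum_{-n\le x<n}\big(m(x,n)\,w(x,n)-m(x,-n-1)\,w(x,-n)\big).
\end{multline*}
The derivative of $\operatorname{Li}_2(e^{-Q})$ is $-\omega(Q)$, which tends to $-\infty$ as $Q\to0$. So the minimum is attained in the interior. With $P=\omega(Q)$ and $m=\nabla_yw$, the critical point equations are the first equations of \eqref{e:CRlog}, and the second ones hold identically. We thus obtain a solution of size $n$ with the prescribed slopes.

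Its north-east flux equals the outflow through the right and top sides of the square. Since $a,b\le\sigma$, this is at most $\sum\alpha_j+\sum\beta_j$. The same holds at the other corners. Moreover $R_E(y)\le w(x,y)\le-R_W(y)$. Lemma~\ref{l:limit} now gives a solution on $\Z^2$ with the required slopes and with $\gamma\le0$ at each corner. By Lemma~\ref{l:corner}, all $\gamma$ are zero.

\subsection{The general case}
At each corner, add to $\alpha$ the geometric sequence with ratio $1-1/k$ and sum $\gamma+1/k$. Add to $\beta$ the geometric sequence with the same ratio and sum $1/k$, and replace $\gamma$ by $0$. Keeping the values at the base points, we get finite functions which converge pointwise to the four given ones.

For large $k$ these functions are concave, because the given ones are strictly concave at the base points. They tend to $-\infty$ uniformly in large $k$, so condition (i) also holds for large $k$. By Section~\ref{s:finite} the new data belong to solutions $f_k$. Restricting these to sufficiently large squares, we get an approximating sequence. At each corner its flux tends to
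\[
\Gamma=\gamma+\sum\alpha_j+\sum\beta_j.
\]
We can also arrange that $\sigma_k(n_k,y_E+j)\to\alpha_j$ for all $j\ge0$, and likewise on the other half-sides. By Lemma~\ref{l:limit} it remains to prove that each $w_k(v)$ is bounded. This is where we use that \eqref{e:Edrei} is not rational.

\begin{lem}\label{l:mass}
There are points $v$, with both coordinates arbitrarily large, at which $\lim\sigma_k(v)>0$.
\end{lem}

\begin{proof}
Let $x_N=y_E=0$. In the quadrant, $a_k,b_k,\sigma_k$ converge to a nonnegative conserved flow $a,b,\sigma$. Its total inflow is $\Gamma$, by tightness. As in the proof of Lemma~\ref{l:corner}, the limits $\alpha'_y=\lim_x\sigma(x,y)=\lim_xb(x,y)$ and $\beta'_x=\lim_y\sigma(x,y)$ exist. If the lemma fails, only finitely many of them are nonzero, and \eqref{e:diag} gives $\Gamma=\sum\alpha'_y+\sum\beta'_x$.

Let $j\ge0$ be minimal such that $\alpha'_y=0$ for all $y\ge j$. If $j>0$, then row $j$ satisfies \eqref{e:crit} and so is tight. Conservation in the first $j$ rows gives
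\[
\sum_{0\le y<j}b_k(X,y)\le\sum_{0\le y<j}\sigma_k(n_k,y)+C\sum_{X\le x<n_k}Q_k(x,j).
\]
Letting $k\to\infty$ and then $X\to\infty$, we obtain $\sum\alpha'_y\le\sum_{y<j}\alpha_y$. The same argument applies to $\beta'$. So $\Gamma$ is at most a sum of finitely many of the $\alpha_y$ and $\beta_x$, which is impossible for an Edrei triple.
\end{proof}

\begin{lem}
For every $v$ the sequence $w_k(v)$ is bounded.
\end{lem}

\begin{proof}
We drop the index $k$. Bounds are uniform in $k$ but may depend on the point. Set
\[
K(v):=\Delta_xP(v)=\Delta_yQ(v)=m(v-e_1)+m(v-e_2)-m(v)-m(v-e_1-e_2).
\]
Then $K\ge-2\min(P,Q)\ge-\log4$.

For large $x$, Lemma~\ref{l:retain} shows that $Q(x,y_E)$ is bounded. As $Q\ge0$ and $K$ is bounded below, $\nabla_yQ(x,y)$ is bounded below for every $y\ge y_E$. By \eqref{e:CRlog} this means $m(x,y)\le m(x-1,y)+O(1)$. In the same way $m(x,y)\le m(x,y-1)+O(1)$ for large $y$ and $x\ge x_N$. Together with Lemma~\ref{l:mass} and $\sigma\le C$, these inequalities show that $m(x,y)$ is bounded whenever $x$ and $y$ are both large.

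The same holds at the other corners. The sum of $K$ over a rectangle is an alternating sum of the values of $m$ at its four corners. Since $K$ is bounded below, it follows that $K$ is bounded at every point. Summing $K$ between row $y$ and a high row, we also get
\[
m(X,y)-m(-X,y)=O(1)
\]
for every large $X$ and every $y$. Now $m(X,y)$ is bounded above for $y\ge y_E$ and below for $y<y_E$. On the other hand $m(-X,y)$ is bounded below for $y\ge y_W$ and above for $y<y_W$. So $m(X,y)$ is bounded for $y$ outside the interval
\[
I=[\min(y_E,y_W),\ \max(y_E,y_W)),
\]
and the values with $y\in I$ are all bounded from the same side.

Suppose one of these values is unbounded. Then along a subsequence there is a row $y$ with
\begin{equation}\label{e:blow}
|\nabla_xP(X,y)|=|m(X,y-1)-m(X,y)|\to\infty.
\end{equation}
Since $\Delta_xP$ is bounded and $P\ge0$, it follows that $P\to\infty$ at every point of this row. So $Q\to0$ there. Since $\Delta_yQ$ is bounded and $Q\ge0$, the function $Q$ is then bounded at every point of $\Z^2$. By Lemma~\ref{l:retain}, $w$ is therefore bounded at every point of the rows $y_E$ and $y_W$. Thus $\sum_{y\in I}m(X,y)$ is bounded, and so is each of its terms. This contradicts \eqref{e:blow}.

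Hence $m(\pm X,y)$ is bounded for every $y$, and by Lemma~\ref{l:retain} so is $w(\pm X,y)$. As $w$ is monotone in $x$ and $X$ is arbitrarily large, the lemma follows.
\end{proof}

Lemma~\ref{l:limit} now provides a solution with the given datum. It has degree two by Theorem~\ref{t:main}.(2). This completes the proof of Theorem~\ref{t:main}.

\end{document}
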